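\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\bQ{\mathbb Q}
\def\bT{\mathbb T}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\la{\lambda}
\def\ph{\varphi}
\def\eps{\varepsilon}
\def\om{\omega}
\def\one{\mathbf 1}
\def\dist{\operatorname{dist}}
\def\err{\operatorname{err}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\title[Return times along polynomial sequences]{A maximal modulation theorem\\ and return times along polynomial sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

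Two pointwise ergodic theorems of Bourgain appear together in \cite{Bo}. Call a \emph{system} an invertible measure preserving transformation of a standard probability space. The first theorem says that, for every system $(X,\mu,T)$, $P\in\bZ[n]$ and $f\in L^2(X)$, the averages of $f(T^{P(n)}x)$ converge almost everywhere. The second is the return times theorem, proved there in an appendix with Furstenberg, Katznelson and Ornstein. It says that, given $f\in L^\infty(X)$, almost every $x$ has the following property: for \emph{every} system $(Y,\nu,S)$ and every $g\in L^1(Y)$, the averages of $f(T^nx)g(S^ny)$ converge for almost every $y$.

Demeter, Lacey, Tao and Thiele \cite{DLTT} later proved maximal inequalities for return times and showed that the subject is close to Carleson's theorem on Fourier series. Recently Fornal and Krause \cite{FK} obtained the return times theorem along the primes.

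\smallskip

We ask whether the two theorems of Bourgain can be combined. As far as we know, this has been open for every nonlinear $P$, including $P(n)=n^2$.

The first theorem, applied to $T\times S$, gives convergence for $x$ outside a null set which depends on $S$ and $g$. The problem is to remove this dependence. Already when $S$ ranges over the rotations of the circle, one must control a supremum over all frequencies $\la$ of sums weighted by $e(\la P(n))$, where $e(t)=e^{2\pi it}$. We solve both the ergodic problem and the corresponding problem for singular integrals.

\begin{theorem}\label{main}
Let $P$ be a polynomial with integer coefficients.
\begin{enumerate}
\item[\rm(i)] For every system $(X,\mu,T)$ and $f\in L^2(X)$ there is a set $X_f\subset X$ of full measure such that, for every $x\in X_f$, every system $(Y,\nu,S)$ and every $g\in L^2(Y)$, the averages
$$
\frac1N\sum_{n=1}^Nf(T^{P(n)}x)\,g(S^{P(n)}y)
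$$
converge for $\nu$-almost every $y$.
\item[\rm(ii)] The following operator is bounded on $\ell^2(\bZ)$:
$$
\mathcal C_Pf(x)=\sup_{\la\in\bR}\,\sup_{N\ge1}\Big|\sum_{0<|n|\le N}f\big(x-P(n)\big)\frac{e(\la P(n))}n\Big|\ .
$$
\end{enumerate}
\end{theorem}

Part (i) contains a Wiener--Wintner theorem: for $x\in X_f$, the averages of $f(T^{P(n)}x)e(\la P(n))$ converge for all $\la$ simultaneously.

For $P(n)=n$, part (ii) is the Carleson--Hunt theorem in $L^2$. Without the two suprema it is due to Arkhipov and Oskolkov \cite{AO}. It is a discrete counterpart of the problem of Pierce and Yung \cite{PY} on maximally modulated singular Radon transforms, whose modulation invariant cases have been studied in Euclidean space by Becker \cite{Be} and by Hsu and Lie \cite{HL}. Earlier discrete results include \cite{KR}, where there is no Radon structure and no linear phase, and \cite{CHKLP}, on the primes with a restricted set of frequencies. We do not decide whether (ii) holds on $\ell^p$ for $p\ne2$.

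Both parts follow from one decomposition. In Theorem \ref{single} we show that, at a single scale, the linearized operator is small unless the linearizing function $\la(x)$ is often close to one value. In Theorem \ref{decomp} we use this to replace the polynomial averages, at all scales at once, by ordinary averages with a periodic weight. The maximal inequalities are derived in Section \ref{sec-max}, and convergence in Section \ref{sec-rt}.

We linearize the supremum and pass to the adjoint, as in the proof of the maximal restriction theorem of M\"uller, Ricci and Wright \cite{MRW}. They then square the adjoint, showing that this step tolerates an arbitrary measurable parameter. Here the parameter is the frequency $\la(x)$, and we use Hua's mean value estimate and a Gowers norm of the adjoint. For the analysis of that norm we follow the scheme of \cite{PSS,KKL2}, where closely related single-scale problems are treated, and we use the theorems of \cite{KKL1,LSS,Le}. As in Kova\v c's work on maximal restriction \cite{Ko}, the Christ--Kiselev argument \cite{CK} turns $L^2$--$L^q$ bounds into variational ones.

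The main obstacle in summing over scales is that the major arc approximations to our averages are not positive, so that the supremum over $\la$ can no longer be bounded by taking absolute values. We therefore use them only on a small set of frequencies, which changes with the position and the scale. The distinction between frequently and rarely chosen frequencies goes back to Fefferman \cite{Fe}.

\section{The linearized operator at a single scale}\label{sec-single}

We may assume that $P$ has degree $d\ge1$. Let $a$ be its leading coefficient. All constants may depend on $P$. We write $\bT=\bR/\bZ$, $\|t\|=\dist(t,\bZ)$, $\widehat f(\xi)=\sum_xf(x)e(-x\xi)$, and $m(D)$ for the operator with Fourier multiplier $m$. For a finite interval $I\subset\bZ$, the spaces $L^p(I)$ refer to normalized counting measure, and $I^*$ is the concentric dilate of $I$ by a sufficiently large constant.

We recall three classical estimates. A real polynomial $\sum_ip_in^i$ is called \emph{$(M,N)$-major} if there is an integer $1\le b\le M$ with $\|bp_i\|\le MN^{-i}$ for all $i\ge1$. Weyl's inequality, in the form \cite[Prop. 4.3]{GT}, says that a polynomial $p$ of bounded degree with $|\sum_{n=1}^Ne(p(n))|\ge N/M$, $M\ge2$, is $(M^C,N)$-major. Next, there is $\sigma>0$ such that, if $\theta\in\bQ/\bZ$ has reduced denominator $b$,
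\be\label{gauss}
\cG(\theta)=\frac1b\sum_{n=1}^be\big(-\theta P(n)\big)\qquad\text{satisfies}\qquad|\cG(\theta)|\lesssim b^{-\sigma}\ .
\ee
Finally, for a sufficiently large even integer $k_0$, which we fix,
\be\label{hua}
\mu_N(\xi)=\frac1N\sum_{n=1}^Ne\big(-\xi P(n)\big)\qquad\text{satisfies}\qquad\int_\bT|\mu_N|^{k_0}\lesssim N^{-d}\ .
\ee
For \eqref{gauss} and \eqref{hua} see \cite{Hua}.

Let $\ell=N^d$, let $I$ be an interval of length $\ell$, and put
$$
B_\la f(x)=\frac1N\sum_{n=1}^Nf\big(x-P(n)\big)e\big(\la P(n)\big)\ .
$$
Since $|B_\la f|\le\mu_N(D)|f|$, the Hausdorff--Young inequality and \eqref{hua} give
\be\label{improving}
\big\|\sup_\la|B_\la f|\big\|_{L^{p_0'}(I)}\lesssim\|f\|_{L^{p_0}(I^*)}\ ,\qquad\frac1{p_0}=\frac12+\frac1{2k_0}\ .
\ee
If $R\subset\bT$ is $\ell^{-1}$-separated, the large sieve inequality, applied to $\la\mapsto(B_\la f(x))^{k_0/2}$, gives
$$
\sum_{\rho\in R}|B_\rho f(x)|^{k_0}\lesssim\ell\int_\bT|B_\la f(x)|^{k_0}\,d\la\lesssim\|f\|_\infty^{k_0}\ .
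$$
In the last step we expanded the even power and used \eqref{hua}. Interpolating with \eqref{improving}, we obtain, with $k=k_0(k_0+1)$,
\be\label{ellk}
\Big\|\Big(\sum_{\rho\in R}|B_\rho f|^k\Big)^{1/k}\Big\|_{L^q(I)}\lesssim\|f\|_{L^2(I^*)}
\ee
for $q\le2/(p_0-1)$, and in particular for $q\le p_0'$. For the rest of the paper we fix exponents with
\be\label{exponents}
2<r<q\ ,\qquad\frac12-\frac1q\le\min\Big\{\frac\sigma4,\frac1{20k}\Big\}\ .
\ee
Then $q<\min\{3,p_0'\}$.

\begin{theorem}\label{single}
Let $E\subset I$, $\la:E\to\bT$ and $0<\delta<1$. Assume that every arc of length $\ell^{-1}$ contains $\la(x)$ for at most $\delta\ell$ points $x\in E$. Then $Bf(x)=\one_E(x)B_{\la(x)}f(x)$ satisfies
$$
\|Bf\|_{L^q(I)}\le C\exp\big(-(\log1/\delta)^c\big)\|f\|_{L^2(I^*)}\ ,
$$
where $C,c>0$ depend only on $P$.
\end{theorem}

We first state the results from higher order Fourier analysis that we need, with the terminology of \cite{GT,Le,LSS}. For $M\ge10$, the symbol $M'$ denotes a quantity $\exp((\log M)^{O(1)})$, which may change from line to line. An \emph{$M$-nilsequence} is a sequence $\ph(m)=\Phi(u(m)\Gamma)$, where $G/\Gamma$ is a filtered nilmanifold of degree $O(1)$, dimension at most $\log M$ and complexity at most $M$, $u$ is a polynomial sequence, and $\|\Phi\|_{\rm Lip}\le M$. The group $G$ is connected and simply connected, and $G_{(1)}=G,G_{(2)},\dots$ is its lower central series. We say that $\ph$ has step $\tau$ if $G_{(\tau+1)}$ is trivial. Horizontal characters are homomorphisms $G\to\bR$ which map $\Gamma$ into $\bZ$. We write $\Delta_hF(z)=F(z)\overline{F(z+h)}$.

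\begin{enumerate}
\item[(A)] (Kravitz, Kuca and Leng; a special case of the main theorem of \cite{KKL1}.) There is $t=t(d)$ with the following property. Let $f_0,f_1,f_2$ be functions on $\bZ^2$, bounded by $1$ and supported in a square of side $O(\ell)$, with
$$
\Big|\frac1N\sum_{n=1}^N\sum_zf_0(z)f_1\big(z-P(n)e_1\big)f_2\big(z-P(n)e_2\big)\Big|\ge\frac{\ell^2}M\ .
$$
Then either $N\le M^C$ or
$$
\sum_{h,h'\in\bZ^t}\Big|\sum_z\Big(\prod_{i=1}^t\Delta_{h_ie_1}\Delta_{h_i'(e_1-e_2)}\Big)f_1(z)\Big|\ge M^{-C}\ell^{2t+2}\ .
$$

\item[(B)] (Leng, Sah and Sawhney \cite{LSS}.) If $|F|\le1$ and the normalized Gowers norm $U^{2t+1}$ of $F$ on $I^*$ is at least $1/M$, then $|\sum_{I^*}F\overline\ph|\ge\ell/M'$ for some $M'$-nilsequence $\ph$.

\item[(C)] (Leng \cite{Le}; see also \cite[\S5]{LSS}.) Let $\ph$ be an $M$-nilsequence of step $\tau$, and let $\Phi$ transform under $G_{(\tau)}$ by a character $\xi$ of height at most $M$. If $|\sum_{n=1}^N\ph(n)|\ge N/M$, then either $N\le M'$, or there are at most $\dim G$ horizontal characters $\chi_i$, of height at most $M'$, such that each $\chi_i\circ u$ is $(M',N)$-major and $\xi$ is trivial on $(\bigcap_i\ker\chi_i)_{(\tau)}$.

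\item[(D)] (Factorization; \cite[\S9]{GT}, with the bounds of \cite{Le}.) If $\chi_i$ are horizontal characters of height at most $M$ and each $\chi_i\circ u$ is $(M,\ell)$-major, then $u=u_1u'u_2$. Here $u'$ is a polynomial sequence in $\bigcap_i\ker\chi_i$, $u_1$ is $(M',\ell)$-smooth on $|m|\le C\ell$, and $u_2$ is $M'$-rational, with $u_2(m)\Gamma$ periodic of period at most $M'$.
\end{enumerate}

In the sources, (C) and (D) are phrased with smoothness norms. The two formulations agree after the $\chi_i$ are replaced by integer multiples, which does not change their kernels. We also use the standard facts, proved with these bounds in the appendices of \cite{Le}, that the following operations replace $M$ by at most $M'$: approximating $\Phi$ within $M^{-2}$ by a sum of $M'$ functions which transform by characters of $G_{(\tau)}$ of height at most $M'$; translating $\Phi$ by an element of size at most $M$; passing to an $M$-rational subgroup or quotient.

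\begin{proof}[Proof of Theorem \ref{single}]
We may assume $I=[0,\ell)$. Let $\eta>0$ be the norm of $B$ from $L^\infty(I^*)$ to $L^1(I)$, and put $M=10/\eta$. Interpolation with \eqref{improving} bounds the norm from $L^{q'}$ to $L^q$ by $C\eta^c$. So it suffices to prove that
\be\label{goal}
\delta\ge1/M'\ .
\ee
As $E$ is not empty, $\delta\ge1/\ell$. Hence \eqref{goal} holds whenever the first alternative in (A) or (C) occurs, and we disregard these alternatives.

Choose $h$ on $I$ with $|h|\le1$ such that $F=B^*h$ has $\sum|F|\ge\eta\ell$. Then $|F|\le1$, and
$$
\sum_xBF(x)\overline{h(x)}=\sum_x|F(x)|^2\gtrsim\eta^2\ell\ .
$$
To remove the linearizing function we add a variable, setting
\begin{gather*}
f_0(x,y)=\one_E(x)\overline{h(x)}e\big(\la(x)y\big)\one_I(y)\ ,\qquad f_1(x,y)=F(x)\one_{I^*}(y)\ ,\\
f_2(x,y)=\one_E(x)e\big(-\la(x)y\big)\one_{I^*}(y)\ .
\end{gather*}
The trilinear form in (A) then equals $\ell\sum BF\,\overline h$. In the conclusion of (A) the sum in $y$ factors out and is $O(\ell)$. By the Cauchy--Schwarz inequality,
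$$
\sum_{h\in\bZ^{2t}}\Big|\sum_x\Delta_{h_1}\cdots\Delta_{h_{2t}}F(x)\Big|^2\ge M^{-C}\ell^{2t+2}\ ,
$$
which is a lower bound for the $U^{2t+1}$ norm of $F$. By (B), $F=B^*h$ correlates with an $M'$-nilsequence $\ph$. Therefore
\be\label{large}
\|B\ph\|_{L^1(I)}\ge1/M'\ .
\ee
We shall reduce the step of $\ph$ while keeping \eqref{large}.

\begin{lemma}\label{compose}
Let $p$ be a real polynomial of bounded degree and $x\in I$. If $n\mapsto p(x-P(n))$ is $(M,N)$-major, then $p$ is $(CM,\ell)$-major.
\end{lemma}

\begin{proof}
Write $p(x+m)=\sum_i\beta_im^i$. The coefficient of $n^{id}$ in $p(x-P(n))$ is $(-a)^i\beta_i$ plus a combination of the $\beta_{i'}$, $i'>i$, with bounded integer coefficients. Downward induction gives an integer $1\le b\le CM$ with $\|b\beta_i\|\le CM\ell^{-i}$ for all $i\ge1$. The coefficients of $p$ are $\sum_{i'\ge i}\binom{i'}i(-x)^{i'-i}\beta_{i'}$, and $|x|\le\ell$.
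\end{proof}

Suppose that $\ph$ in \eqref{large} has step $\tau\ge2$. Expanding $\Phi$ and using the triangle inequality, we may assume that $\Phi$ transforms under $G_{(\tau)}$ by a character $\xi$. Pick one $x\in E$ with $|B\ph(x)|\ge1/M'$, and apply (C) on $G\times\bR$ to the function $\Phi\otimes e(\cdot)$ and the sequence
$$
n\longmapsto\big(u(x-P(n)),\ \la(x)P(n)\big)\ .
$$
This sequence is polynomial if the filtration $(G_i)$ is replaced by $(G_{\lceil i/d\rceil})$ and $\bR$ is given degree $d$. We obtain horizontal characters $(\chi_i,n_i)$ of $G\times\bR$, with $n_i\in\bZ$.

If all $n_i$ vanish, let $\chi_i'=\chi_i$. Otherwise, say $n_1\ne0$, let $\chi_i'=n_1\chi_i-n_i\chi_1$. In both cases $G'=\bigcap_i\ker\chi_i'$ is the projection to $G$ of the common kernel of the $(\chi_i,n_i)$. Since $\bR$ is central and $\tau\ge2$, $\xi$ is trivial on $G'_{(\tau)}$. Moreover each $\chi_i'(u(x-P(n)))$ is $(M',N)$-major. By Lemma \ref{compose} and (D), $u=u_1u'u_2$ with $u'$ in $G'$.

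Take a partition of unity on $I^*$ consisting of at most $M'$ functions $w$. Each $w$ is the product of a tent function of width $\ell/M'$ and the indicator of a residue class modulo the period of $u_2\Gamma$. If the tents are narrow enough, then on the support of $w$ the sequence $\ph$ differs by less than half the right-hand side of \eqref{large} from
$$
\ph_w(m)=\Phi\big(z_1z_2\cdot z_2^{-1}u'(m)z_2\,\Gamma\big)\ ,
$$
with fixed $z_1,z_2\in G$ of size at most $M'$. The subgroup $G'$ is normal, and $\Phi(z_1z_2\,\cdot)$ is invariant under $G'_{(\tau)}$. So $\ph_w$ is an $M'$-nilsequence on $G'/G'_{(\tau)}$, of step $\tau-1$.

For some $w$ we have $\|B(w\ph_w)\|_{L^1(I)}\ge1/M'$. Since $w$ is a superposition of characters $e(\beta m)$ with total mass at most $1$, \eqref{large} holds for some $e(\beta\,\cdot)\ph_w$, which also has step $\tau-1$.

After $O(1)$ repetitions the step is $1$. One more Fourier expansion gives \eqref{large} with $\ph(m)=e(p(m))$, for a real polynomial $p$ of bounded degree. Thus there are at least $\ell/M'$ points $x\in E$ with $|B\ph(x)|\ge1/M'$. For each of them, Weyl's inequality and Lemma \ref{compose} show that $p(m)-\la(x)m$ is $(M',\ell)$-major. In particular $\|b(p_1-\la(x))\|\le M'/\ell$ for some $b\le M'$. These conditions confine $\la(x)$ to $M'$ arcs of length $\ell^{-1}$, which proves \eqref{goal}.
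\end{proof}

\section{A decomposition valid at all scales}\label{sec-decomp}

We call $\psi\in C_c^\infty(\bR\setminus\{0\})$ \emph{admissible} if $\|\psi^{(n)}\|_\infty\le C^{n+1}(n!)^2$ for all $n$. Fix such a $\psi$, on which constants may now depend. Let $f$ be finitely supported on $\bZ$, and put
\be\label{ms}
m_s^x(\la)=\sum_nf\big(x-P(n)\big)e\big(\la P(n)\big)\psi_s(n)\ ,\qquad\psi_s(n)=2^{-s}\psi(2^{-s}n)\ .
\ee
Let $\kappa(m)\,dm$ be the image of $\psi(t)\,dt$ under $t\mapsto at^d$. Then $\kappa$ is admissible, so that $\Psi=\widehat\kappa$ and each of its derivatives are $O(\exp(-c|u|^{1/2}))$.

We use the parameters
$$
\ell_j=2^{dj}\ ,\qquad L_j=\exp(j^{1/3})\ ,\qquad Q_j=L_j^{(6k+2)/\sigma}\ ,
$$
and $\eps_j$ stands for any quantity of the form $C\exp(-j^c)$. Let $\Theta_j\subset\bT$ be the set of rationals with denominator at most $Q_j$. Let $\mathcal I_j$ and $\Omega_j$ be the dyadic partitions of $\bZ$ into intervals of length $\ell_j$ and of $\bT$ into arcs of length $\ell_j^{-1}$. Define
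\begin{align*}
\gamma_j^x(\xi)&=\sum_{\theta\in\Theta_j}\cG(\theta)\widehat f(\xi+\theta)e\big((\xi+\theta)x\big)\ ,\\
K_s\gamma(\la)&=\int_\bR\Psi(\ell_s\beta)\gamma(\la+\beta)\,d\beta\ .
\end{align*}
With $\kappa_s=\ell_s^{-1}\kappa(\cdot/\ell_s)$ and $W_j(m)=\sum_{\theta\in\Theta_j}\cG(\theta)e(\theta m)$, Fourier inversion gives
\be\label{model}
K_s\gamma_j^x(\la)=\sum_mf(x-m)e(\la m)W_j(m)\kappa_s(m)\ .
\ee

For a bounded function $\gamma$ and an arc $\om$, let $[\gamma]_\om$ be the $q$-variation on $\om$ of a primitive of $\gamma$. That is, $[\gamma]_\om=\sup(\sum_i|\int_{\om_i}\gamma|^q)^{1/q}$, over disjoint subarcs $\om_i\subset\om$. We put
$$
\|\gamma\|_{(j)}=\Big(\sum_{\om\in\Omega_j}[\gamma]_\om^{2k}\Big)^{1/2k}\ .
$$
Integration by parts on each arc shows that
\be\label{tails}
|K_s\gamma(\la)|\lesssim\sum_{\om\in\Omega_j}\exp\big(-c(\ell_s\dist(\la,\om))^{1/2}\big)[\gamma]_\om\ ,\qquad s\ge j\ .
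\ee

Similarly, let $\cV_\om f(y)$ be the $r$-variation on $\om$ of a primitive of $\xi\mapsto\widehat f(\xi)e(\xi y)$. The variation-norm Carleson theorem \cite{OSTTW} states that $\|\cV_\bT f\|_2\lesssim\|f\|_2$ for $r>2$. (It is proved on $\bR$, and passes to $\bZ$ by sampling band-limited functions.) Applied to each $\one_\om(D)f$, it gives
\be\label{osttw}
\sum_{\om\in\Omega_j}\|\cV_\om f\|_2^2\lesssim\|f\|_2^2\ .
\ee
We also have the crude bound
\be\label{crude}
[\gamma_j^x]_\om\lesssim Q_j^2\,\cV_\bT f(x)\ .
\ee

\begin{theorem}\label{decomp}
Let $s_0$ be sufficiently large. For every $x\in\bZ$ there are a union $U^x$ of arcs of $\Omega_{s_0}$, measurable sets $E^x_{j,i}\subset\bT$, and bounded functions $\gamma^x_{j,i}$ and $\err_s^x$ on $\bT$, such that for all $s\ge s_0$
\be\label{identity}
m_s^x=\one_{U^x}K_s\gamma_{s_0}^x+\sum_{s_0<j\le s}\ \sum_{i=1}^3\one_{E^x_{j,i}}K_s\gamma^x_{j,i}+\err_s^x\ ,
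\ee
and such that $\cN(x)=\sum_{j,i}\|\gamma^x_{j,i}\|_{(j)}+\sum_s\sup_\bT|\err_s^x|$ satisfies $\|\cN\|_2\le\eps_{s_0}\|f\|_2$.
\end{theorem}

\begin{proof}
For $I\in\mathcal I_j$ put $\varpi_I(y)=\ell_j^{-1}(1+\dist(y,I)/\ell_j)^{-2}$ and
$$
\alpha_I^2=\|f\|_{L^2(I^*)}^2+\sum_y\varpi_I(y)\sum_{\om\in\Omega_j}\cV_\om f(y)^2\ .
$$
By \eqref{osttw},
\be\label{sumI}
\sum_{I\in\mathcal I_j}\ell_j\alpha_I^2\lesssim\|f\|_2^2\ .
\ee
All $L^p(I)$ norms below are in the variable $x$.

\begin{lemma}\label{level}
Let $j$ be large, $I\in\mathcal I_j$, and let $\cU\subset\Omega_j$ have at most $L_j^{2k}$ elements. Then
\begin{align}
\Big\|\Big(\sum_{\om\in\cU}[\gamma_j^x]_\om^k\Big)^{1/k}\Big\|_{L^2(I)}&\le j^C\alpha_I\ ,\label{la}\\
\Big\|\max_{\om\in\cU}\,[\gamma_j^x]_\om\Big\|_{L^2(I)}&\le\eps_j\alpha_I+L_j^{1/2}\max_{\om\in\cU}\big\|[\gamma_j^x]_\om\big\|_{L^2(I)}\ ,\label{lb}\\
\Big\|\Big(\sum_{\om\in\cU}[\gamma_j^x-\gamma_{j-1}^x]_\om^k\Big)^{1/k}\Big\|_{L^2(I)}&\le\eps_j\alpha_I\ .\label{lc}
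\end{align}
\end{lemma}

\begin{proof}
We drop the index $j$ from $\ell,L,Q$. Let $H=\lceil\log_2(2L^{2k})\rceil\lesssim j^{1/3}$, and let $\xi_\om$ be the midpoint of $\om$.

\emph{Step 1: clusters.} Join $\om,\om'\in\cU$ by an edge if $\|\xi_\om+\theta-\xi_{\om'}-\theta'\|\le\ell^{-1}$ for some $\theta,\theta'\in\Theta_j$. We decompose this graph by the usual ball-growing argument, cf. \cite{LS}. Around any vertex there is a ball of radius $n<H$ such that the ball of radius $n+1$ has at most twice as many vertices. Declare the smaller ball a cluster, remove the larger one, and continue in the remaining graph.

The clusters so obtained are pairwise non-adjacent and contain at least half of the vertices. Give them one colour, and start again with the vertices left over. In this way $\cU$ is partitioned into clusters of radius less than $H$, with at most $H$ colours.

Fix a cluster, and let $\xi_0$ be the midpoint of its central arc. Following a path from the centre, we find for each $\om$ in the cluster a rational $\rho_\om\in\bT$, with denominator at most $Q^{2H}$, such that
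$$
\om\subset\xi_0+\rho_\om+[-w,w]\ ,\qquad w=(H+1)/\ell\ .
$$
Each value of $\rho_\om$ occurs $O(H)$ times. Let $R_0$ be the set of these values and $R=R_0+\Theta_j$, so that $|R|\le L^{2k}Q^2$. Differences of elements of $R$ have denominator at most
\be\label{height}
Q^{4H+2}=\exp\big(O(j^{2/3})\big)\le2^{j/2}\ .
\ee
In particular $R$ is $2^{-j/2}$-separated.

For a function $c$ on $\bQ/\bZ$ and $v\in\ell^2(R)$ put
$$
\cE_cv(x,\rho_0)=\sum_{\rho\in R}c(\rho-\rho_0)\,v_\rho\,e(\rho x)\ ,\qquad x\in I,\ \rho_0\in R_0\ .
$$
Define $v(\xi,y)\in\ell^2(R)$ by
$$
v_\rho(\xi,y)=\int_0^\xi\widehat f(\xi_0+\rho+\zeta)e(\zeta y)\,d\zeta\ ,\qquad|\xi|\le w\ .
$$
For $c=\cG\one_{\Theta_j}$, the derivative in $\xi$ of $\cE_c\big(v(\xi,x)\big)(x,\rho_\om)$ is $e(-\xi_0x)\gamma_j^x(\xi_0+\rho_\om+\xi)$. So, with $V^q_\xi$ denoting the $q$-variation on $[-w,w]$,
\be\label{link}
[\gamma_j^x]_\om\le V^q_\xi\,\cE_c\big(v(\xi,x)\big)(x,\rho_\om)\ .
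\ee
The same holds for $\gamma_j^x-\gamma_{j-1}^x$, with $c=\cG\one_{\Theta_j\setminus\Theta_{j-1}}$.

\emph{Step 2: the operators $\cE_c$.} Suppose first that $|c|\lesssim Q^{-\sigma}$ on $R-R_0$. For fixed $\rho_0$, the norm of $\cE_c$ from $\ell^2(R)$ to $L^2(I)$ is $O(Q^{-\sigma})$, by the large sieve inequality. Its norm into $L^\infty(I)$ is $O(L^kQ^{1-\sigma})$. Interpolating, summing over $\rho_0$, and using \eqref{exponents}, we get
\be\label{smallc}
\|\cE_c\|_{\ell^2(R)\to L^q(I;\ell^k(R_0))}\lesssim L^{3k}Q^{-\sigma/2}=L^{-1}\ .
\ee
This applies to $c=\cG\one_{\Theta_j\setminus\Theta_{j-1}}$, by \eqref{gauss} and $Q_{j-1}\sim Q$.

Let $N=2^j$. By \eqref{height}, $\mu_N=\cG+O(2^{-j/2})$ on $R-R_0$, so \eqref{smallc} also applies to $c=\cG\one_{\Theta_j}-\mu_N$. On the other hand,
$$
\cE_{\mu_N}v(x,\rho_0)=B_{\rho_0}F(x)\ ,\qquad F(x)=\sum_{\rho\in R}v_\rho e(\rho x)\ ,
$$
and $\|F\|_{L^2(I^*)}\lesssim\|v\|_2$. Thus, for $c=\cG\one_{\Theta_j}$, \eqref{ellk} shows that $\cE_c$ has norm $O(1)$ into $L^q(I;\ell^k(R_0))$.

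For \eqref{lb}, choose $\om(x)\in\cU$ attaining the maximum. At most $L$ arcs are chosen by more than $\ell/L$ points, and these points contribute the last term in \eqref{lb}. Let $E$ be the set of the other points $x\in I$ for which $\om(x)$ lies in our cluster. On $E$, the function $\la(x)=\rho_{\om(x)}$ satisfies the hypothesis of Theorem \ref{single} with $\delta=CH/L$. Hence, for $c=\cG\one_{\Theta_j}$, the operator
$$
v\longmapsto\one_E(x)\,\cE_cv(x,\rho_{\om(x)})
$$
has norm at most $\eps_j$ into $L^q(I)$.

\emph{Step 3: variation.} Let $\cE$ be any linear operator from $\ell^2(R)$ to $L^q(I;\ell^k)$, the scalar case included. If $v(\xi)$ is a continuous path in $\ell^2(R)$ with $r$-variation $V$, then
\be\label{chain}
\big\|V^q_\xi\,\cE v(\xi)\big\|_{L^q(I;\ell^k)}\lesssim\|\cE\|\,V\ .
\ee
Indeed, reparametrize the path on $[0,1]$ so that it is $\frac1r$-H\"older with constant $V$, and let $v_J$ be its increment over a dyadic interval $J$. Pointwise,
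$$
V^q\cE v\le2\sum_{i\ge0}\Big(\sum_{|J|=2^{-i}}|\cE v_J|^q\Big)^{1/q}\ .
$$
Since $k\ge q$, Minkowski's inequality bounds the norm of the $i$-th term by $2^{i/q-i/r}\|\cE\|V$. This proves \eqref{chain}.

The function $y\mapsto v(\xi,y)$ has spectrum in $[-w,w]$. Hence
$$
v(\xi,x)=\sum_yw\,\phi\big(w(x-y)\big)v(\xi,y)
$$
for a fixed Schwartz function $\phi$, and the kernel is $O(H\varpi_I(y))$ for $x\in I$. Since $r\ge2$, the square of the $r$-variation of $v(\cdot,y)$ is at most $\sum_{\rho}\cV_{J_\rho}f(y)^2$, where $J_\rho=\xi_0+\rho+[-w,w]$. Applying \eqref{chain} for each $y$, we obtain
\be\label{cluster}
\big\|V^q_\xi\,\cE\big(v(\xi,x)\big)(x)\big\|_{L^q(I;\ell^k)}^2\lesssim H^2\|\cE\|^2\sum_y\varpi_I(y)\sum_{\rho\in R}\cV_{J_\rho}f(y)^2\ .
\ee

\emph{Step 4: summation over clusters.} Each $J_\rho$ meets $O(H)$ arcs of $\Omega_j$. Conversely, a fixed arc of $\Omega_j$ meets at most one $J_\rho$ from each cluster. If it does, it lies within $O(H/\ell)$ of a point $\xi_\om+\theta$ with $\om$ in that cluster and $\theta\in\Theta_j$. Such points are $\ell^{-1}$-separated for distinct clusters of one colour, so only $O(H^2)$ clusters are involved. Therefore
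$$
\sum_{\text{clusters}}\ \sum_{\rho\in R}\cV_{J_\rho}f(y)^2\lesssim H^3\sum_{\om\in\Omega_j}\cV_\om f(y)^2\ .
$$
Now sum \eqref{cluster} over the clusters, and use \eqref{link} with the three operator bounds of Step 2. Powers of $H$ are absorbed into $j^C$ or $\eps_j$, and \eqref{la}--\eqref{lc} follow.
\end{proof}

We return to the proof of Theorem \ref{decomp}. For $I\in\mathcal I_j$ let
$$
\cB(I)=\big\{\om\in\Omega_j:\ \|[\gamma_j^x]_\om\|_{L^2(I)}>\alpha_I/L_j\big\}\ .
$$
By \eqref{la} and Minkowski's inequality, every subfamily of $\cB(I)$ with at most $L_j^{2k}$ elements has at most $(j^CL_j)^k$ elements. So the same bound holds for $\cB(I)$. For $x\in I$, let $U_j=U_j^x$ be the union of the arcs of $\Omega_j$ at distance at most $j^2/\ell_j$ from an arc of $\cB(I)$. It consists of at most $j^CL_j^k$ arcs.

We first claim that, for $s\ge s_0$ and $I\in\mathcal I_s$,
\be\label{onescale}
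\Big\|\sup_\la\big|m_s^x(\la)-\one_{U_s}(\la)K_s\gamma_s^x(\la)\big|\Big\|_{L^2(I)}\le\eps_s\alpha_I\ .
\ee
The circle method gives, uniformly in $\xi$,
\be\label{circle}
\sum_ne\big(-\xi P(n)\big)\psi_s(n)-\sum_me(-\xi m)W_s(m)\kappa_s(m)=O(Q_s^{-\sigma})\ .
\ee
To see this, note that the second sum is the periodization of $\sum_{\Theta_s}\cG(\theta)\Psi(\ell_s(\xi-\theta))$. Suppose that $\xi=\theta+\beta$, where $\theta$ has denominator at most $2^{s/10}$ and $|\beta|\le2^{s/10}/\ell_s$. Splitting $n$ into residue classes shows that the first sum is $\cG(\theta)\Psi(\ell_s\beta)+O(2^{-s/2})$, and \eqref{gauss} covers the case $\theta\notin\Theta_s$. For all other $\xi$, both sums are $O(2^{-cs})$, by Weyl's inequality and the decay of $\Psi$.

The left-hand side of \eqref{circle} is a trigonometric polynomial of degree $O(\ell_s)$, so its derivative is $O(\ell_sQ_s^{-\sigma})$ by Bernstein's inequality. Plancherel's theorem and the fundamental theorem of calculus in $\la$ then give, for each $\om\in\Omega_s$,
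\be\label{onearc}
\big\|\sup_{\om}|m_s^x-K_s\gamma_s^x|\big\|_{L^2(I)}\lesssim Q_s^{-\sigma}\alpha_I\ .
\ee
Summing over the arcs in $U_s$ takes care of $\la\in U_s$ in \eqref{onescale}.

If $\om\not\subset U_s$, then \eqref{onearc}, \eqref{tails}, the definition of $U_s$, and \eqref{la} for the distant arcs give
\be\label{outside}
\big\|\sup_\om|m_s^x|\big\|_{L^2(I)}\lesssim\alpha_I/L_s\ .
\ee
Linearize the supremum over $\la\notin U_s$ by a function $\la(x)$. At most $L_s$ arcs of $\Omega_s$ contain $\la(x)$ for more than $\ell_s/L_s$ points of $I$. By \eqref{outside}, these points contribute $O(L_s^{-1/2}\alpha_I)$. The other points contribute at most $\eps_s\alpha_I$, by Theorem \ref{single} with $\delta=C/L_s$. Here we use summation by parts to write $m_s^x$ as a combination, of bounded total mass, of the averages $B_\la$ for $P(\pm n)$ with $N\sim2^s$. This proves \eqref{onescale}.

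Next we telescope:
$$
\one_{U_s}K_s\gamma_s^x=\one_{U_{s_0}}K_s\gamma_{s_0}^x+\sum_{s_0<j\le s}\big(\one_{U_j}K_s\gamma_j^x-\one_{U_{j-1}}K_s\gamma_{j-1}^x\big)\ .
$$
The $j$-th term is the sum of $\one_EK_s\gamma$ over the three pairs $(E,\gamma)$ given by
$$
(U_j\setminus U_{j-1},\ \gamma_{j-1}^x)\ ,\qquad(U_{j-1}\setminus U_j,\ -\gamma_j^x)\ ,\qquad(U_j\cup U_{j-1},\ \gamma_j^x-\gamma_{j-1}^x)\ .
$$
Let $E^+$ be the union of the arcs of $\Omega_j$ at distance at most $j/\ell_j$ from $E$. We take $U^x=U_{s_0}$ and, for the $i$-th pair, $E^x_{j,i}=E$ and $\gamma^x_{j,i}=\gamma\one_{E^+}$. Then \eqref{identity} defines $\err_s^x$. By \eqref{tails} and \eqref{crude},
$$
\sum_{s\ge j}\sup_E\big|K_s(\gamma-\gamma\one_{E^+})\big|\lesssim e^{-c\sqrt j}\,Q_j^2\,\cV_\bT f(x)\le\eps_j\cV_\bT f(x)\ .
$$
Together with \eqref{onescale} and \eqref{sumI}, this gives the required bound for the errors.

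It remains to estimate $\|\gamma^x_{j,i}\|_{(j)}$. For $i=2,3$, fix $I\in\mathcal I_j$. As $x$ ranges over $I$, the set $E^+$ takes at most $2^d$ values. Let $\cU$ be the family of the arcs in these sets, so that $|\cU|\le j^CL_j^k\le L_j^{2k}$. For $i=3$ we apply \eqref{lc}. For $i=2$, $\cU$ is disjoint from $\cB(I)$, so the right-hand side of \eqref{lb} is at most $\eps_j\alpha_I$. We combine this with \eqref{la}, using $\|\cdot\|_{\ell^{2k}}^2\le\|\cdot\|_{\ell^k}\|\cdot\|_{\ell^\infty}$. In both cases,
$$
\big\|\,\|\gamma^x_{j,i}\|_{(j)}\big\|_{L^2(I)}\le\eps_j\alpha_I\ .
$$
For $i=1$ we argue as for $i=2$, with $I\in\mathcal I_{j-1}$ and with the arcs of $\Omega_{j-1}$ which meet $E^+$. None of these is in $\cB(I)$, and each contains $2^d$ arcs of $\Omega_j$. By \eqref{sumI} and summation over $j>s_0$, the proof is complete.
\end{proof}

\section{The maximal inequalities}\label{sec-max}

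For a sequence of bounded functions $n_s$ on $\bT$ we write, as in \cite{DLTT},
$$
\|(n_s)\|_*=\sup_{\|g\|_2=1}\big\|\sup_s|n_s(D)g|\big\|_{\ell^2(\bZ)}\ .
$$
This norm does not increase when all $n_s$ are multiplied by one indicator function, and it is at most $\sup_\la(\sum_s|n_s(\la)|^2)^{1/2}$.

We recall Bourgain's multi-frequency lemma \cite[\S4]{Bo}. If $Z\subset\bT$ has at most $J$ points, $J\ge2$, and $O_s$ is the $2^{-s}$-neighbourhood of $Z$, then
\be\label{bourgain}
\|(\one_{O_s})\|_*\lesssim(\log J)^2\ .
\ee
The next lemma is modelled on the way weighted forms of \eqref{bourgain} are used in \cite{DLTT}.

\begin{lemma}\label{weights}
For every bounded $\gamma$ and every $j\ge0$, $\|(K_s\gamma)_{s\ge j}\|_*\lesssim\|\gamma\|_{(j)}$.
\end{lemma}

\begin{proof}
We may assume that $\|\gamma\|_{(j)}=1$ and that $s$ ranges over a finite interval. For $i\ge1$, cut each $\om\in\Omega_j$ with $[\gamma]_\om>2^{-i}$ into pieces on which $[\gamma]\le2^{-i}$. This needs at most $(2^i[\gamma]_\om)^q\le(2^i[\gamma]_\om)^{2k}$ points. Let $Z_i$ be the set of all the points used up to stage $i$, with $Z_0=\emptyset$. Then $|Z_i|\le2^{2ki+1}$.

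On an interval of length $|u|/\ell_j$ we have $[\gamma]\le|u|+2$, and $[\gamma]\le2^{-i}(|u|+2)$ if the interval misses $Z_i$. Moreover,
$$
K_s\gamma(\la)=-\int_\bR\Psi'(u)\int_\la^{\la+u/\ell_s}\gamma(\xi)\,d\xi\,du\ ,
$$
and $\ell_s^{-1}(K_s\gamma)'$ is given by the same formula with $-\Psi''$ in place of $\Psi'$.

Fix $\la$, and consider the $s\ge j$ with $\ell_s\dist(\la,Z_i)\ge2^i$. The points $\la+u/\ell_s$ are monotone in $s$. So the supremum and the $q$-variation of $K_s\gamma(\la)$ over these $s$, as well as $\ell_s^{-1}|(K_s\gamma)'(\la)|$, are bounded by
$$
\int_\bR\big(|\Psi'|+|\Psi''|\big)(u)\,(|u|+2)\big(2^{-i}+\one_{|u|\ge2^i}\big)\,du\lesssim2^{-i}\ .
$$

Let $\vartheta$ be $0$ on $[0,1]$, $1$ on $[2,\infty]$, and linear in between. Put
$$
u_{i,s}(\la)=K_s\gamma(\la)\,\vartheta\big(2^{-i}\ell_s\dist(\la,Z_i)\big)\ ,
$$
so that $K_s\gamma=\sum_{i\ge0}(u_{i,s}-u_{i+1,s})$. Fix $i$ and write $n_s=u_{i,s}-u_{i+1,s}$, $Z=Z_{i+1}$, $J=2^{2k(i+2)}$ and $t=C2^{-i}$. Then $n_s$ is supported in $O_s=\{\la:\dist(\la,Z)\le2^{i+2}/\ell_s\}$ and has Lipschitz constant at most $t\ell_s$. For each $\la$, the supremum and the $q$-variation of $s\mapsto n_s(\la)$ are at most $t$.

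Let $w_s(\la)=n_s(\zeta(\la))$, where $\zeta(\la)$ is a point of $Z$ nearest to $\la$. We have
$$
|n_s-w_s\one_{O_s}|\le t\min\{2,\ell_s\dist(\cdot,Z)\}\one_{O_s}\ ,
$$
and the sum of the squares over $s$ is $O((i+1)t^2)$. So it remains to consider $w_s\one_{O_s}$.

Divide the range of $s$ greedily into blocks $[b',b]$ on which every $n_s(\zeta)$, $\zeta\in Z$, stays within $t/J$ of its initial value. There are at most $1+J^{1+q}\le J^5$ blocks. For $s\in[b',b]$,
$$
w_s\one_{O_s}=w_b\one_{O_b}+\one_{O_s}\cdot w_b\one_{O_{b'}\setminus O_b}+(w_s-w_b)\one_{O_s}\ .
$$
In the third term, split $\bT$ into the at most $J$ level sets of $\zeta(\cdot)$. On each of them $w_s-w_b$ is a constant of size at most $2t/J$, so \eqref{bourgain} bounds this term by $Ct(\log J)^2$ in the norm $\|\cdot\|_*$. The second term obeys the same bound: apply \eqref{bourgain} in each block and sum the squares, the sets $O_{b'}\setminus O_b$ being disjoint.

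The first term takes at most $J^5$ values. By H\"older's inequality, its $2$-variation in $b$ is $O(tJ^{5(1/2-1/q)})$ at each $\la$. The Rademacher--Menshov decomposition into dyadic ranges of blocks, with Plancherel's theorem, loses one further factor $\log J$. By \eqref{exponents}, we have altogether $\|(n_s)\|_*\lesssim(i+1)^22^{-i/2}$, which is summable in $i$.
\end{proof}

\begin{corollary}\label{maxrt}
For $s_0$ sufficiently large, let
$$
\Xi_{s_0}(x)=\min_U\big\|(m_s^x-\one_UK_s\gamma_{s_0}^x)_{s\ge s_0}\big\|_*\ ,
$$
where $U$ ranges over the unions of arcs of $\Omega_{s_0}$. Then
\be\label{twobounds}
\|\Xi_{s_0}\|_2\le\eps_{s_0}\|f\|_2\ ,\qquad\big\|\,\|(m_s^x)_{s\ge0}\|_*\big\|_2\lesssim\|f\|_2\ .
\ee
\end{corollary}

\begin{proof}
By Theorem \ref{decomp} and Lemma \ref{weights}, $\Xi_{s_0}\lesssim\cN$. For the second inequality fix $s_0$. Lemma \ref{weights} and \eqref{crude} bound $\|(K_s\gamma_{s_0}^x)_{s\ge s_0}\|_*$ by $C\cV_\bT f(x)$, and the finitely many $s<s_0$ are trivial.
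\end{proof}

\begin{proof}[Proof of Theorem \ref{main} {\rm(ii)}]
Choose an even function $\phi\in C_c^\infty(-2,2)$, equal to $1$ on $[-1,1]$, such that $\psi(t)=(\phi(t)-\phi(2t))/t$ is admissible. Then $\sum_{s=0}^b\psi_s(n)=\phi(2^{-b}n)/n$ for $n\ne0$. Passing from sharp truncations to these smooth ones costs $C\sup_NN^{-1}\sum_{|n|\le N}|f(x-P(n))|$, which is bounded on $\ell^2$ by \cite{Bo}. So it suffices to bound $\sup_{\la,b}|\sum_{s=s_0}^bm_s^x(\la)|$ for one fixed large $s_0$.

If $d$ is even, then $\kappa=0$. If $d$ is odd, then, with $\phi_0(m)=\phi(|m/a|^{1/d})$,
$$
\sum_{s=j}^b\kappa_s(m)=\pm\frac{\phi_0(m/\ell_b)-\phi_0(m/\ell_{j-1})}{d\,m}\ .
$$
The derivative of the Fourier transform of this function is bounded by a constant times $\ell_b|\widehat{\phi_0}(\ell_b\beta)|+\ell_{j-1}|\widehat{\phi_0}(\ell_{j-1}\beta)|$. Also, $|\int_\la^{\la+\beta}\gamma|\le(2+\ell_j|\beta|)\|\gamma\|_{(j)}$. In either case, integration by parts gives
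$$
\sup_\la\,\sup_{b\ge j}\Big|\sum_{s=j}^bK_s\gamma(\la)\Big|\lesssim\|\gamma\|_{(j)}\ .
$$
Summing \eqref{identity} over $s$ and using \eqref{crude}, we conclude that
$$
\sup_{\la,b}\Big|\sum_{s=s_0}^bm_s^x(\la)\Big|\lesssim\cV_\bT f(x)+\cN(x)\ .
$$
This proves the assertion for finitely supported $f$, and hence for all $f\in\ell^2$.
\end{proof}

\section{Return times along a polynomial sequence}\label{sec-rt}

Let $(X,\mu,T)$ be a system and $f\in L^2(X)$. For $x\in X$ we now define $m_s^x$ and $K_s\gamma_{s_0}^x$ by \eqref{ms} and \eqref{model}, with $f(T^mx)$ in place of $f(x-m)$. We define $\Xi_{s_0}$ accordingly.

For a finite range of $s$, the two quantities in \eqref{twobounds} commute with translations and depend on finitely many values of $f$. So Calder\'on's transference argument \cite{Ca} applies to them. Since there are only finitely many sets $U$, monotone convergence then gives \eqref{twobounds} in $L^2(X)$.

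Given a second system, we use the functional calculus in which $e(\la)$ corresponds to $g\mapsto g\circ S$. Thus
$$
m_s^x(S)g(y)=\sum_nf(T^{P(n)}x)\,g(S^{P(n)}y)\,\psi_s(n)\ .
$$
For smooth functions $n_s$ on $\bT$, transference gives
\be\label{transfer}
\big\|\sup_s|n_s(S)g|\big\|_{L^2(Y)}\le\|(n_s)\|_*\,\|g\|_{L^2(Y)}\ .
\ee

\begin{proof}[Proof of Theorem \ref{main} {\rm(i)}]
Assume first that $f$ and $g$ are bounded, and fix an admissible $\psi$ supported in $(0,\infty)$. Call a numerical sequence \emph{good} if it converges, with limit $0$ in case $\int\psi=0$. Almost every $x$ has the following three properties, none of which refers to a particular second system:
\begin{enumerate}
\item[(a)] $\liminf_{s_0\to\infty}\Xi_{s_0}(x)=0$;
\item[(b)] the conclusion of the return times theorem holds at $x$, for $f$ and both $T$ and $T^{-1}$;
\item[(c)] the averages of $f(T^{P(n)}x)$ converge along every arithmetic progression of $n$.
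\end{enumerate}
Here (a) follows from \eqref{twobounds} and Fatou's lemma, while (b) and (c) are the two theorems of \cite{Bo}.

Fix such an $x$, a system $(Y,\nu,S)$, a large $s_0$, and a set $U$ attaining the minimum in $\Xi_{s_0}(x)$. Write $g=g_1+g_2$, where $g_1$ is the projection of $g$ onto the $S^{\ell_{s_0}}$-invariant functions. The sequence $g_1(S^{P(n)}y)$ is periodic in $n$. So, by (c), $m_s^x(S)g_1(y)$ is good for almost every $y$.

The spectral measure of $g_2$ gives no mass to the endpoints of the arcs of $\Omega_{s_0}$. Apply \eqref{transfer} to $\chi\cdot(m_s^x-\one_UK_s\gamma_{s_0}^x)$, where $0\le\chi\le1$ is smooth and vanishes near these endpoints, and let $\chi$ increase to $1$ away from them. With $g_3=\one_U(S)g_2\in L^2(Y)$, we get
$$
\Big\|\sup_{s\ge s_0}\Big|m_s^x(S)g_2-\sum_mf(T^mx)W_{s_0}(m)\kappa_s(m)\,g_3\circ S^m\Big|\Big\|_{L^2(Y)}\le\Xi_{s_0}(x)\|g\|_2\ .
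$$
The weight $W_{s_0}$ is periodic, and $\kappa$ is supported in a half-line, with $\int\kappa=\int\psi$. By (b), applied to the product of $Y$ with a finite cyclic group, the sum over $m$ is a good sequence for almost every $y$. By (a), it follows that $m_s^x(S)g(y)$ is good for almost every $y$.

Now choose a countable family of admissible functions on $(0,\infty)$, with integral $1$, whose closure in $L^1$ contains the compact set $\{u^{-1}\one_{(0,u]}:1\le u\le2\}$. Apply the above to its members and to their differences. For $x$ outside one null set, and for almost every $y$, the smooth averages of the bounded sequence $f(T^{P(n)}x)g(S^{P(n)}y)$ then converge to a limit which does not depend on the member of the family. Writing $N=u2^s$, we see that the averages over $1\le n\le N$ converge to the same limit.

To pass to $L^2$, take $\psi\ge\one_{[1,2]}$, and let $\cM f(x)$ be the norm $\|(m_s^x)_{s\ge0}\|_*$ formed with $|f|$. Then $\|\cM f\|_2\lesssim\|f\|_2$ by \eqref{twobounds}. By \eqref{transfer}, for every second system,
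$$
\Big\|\sup_N\frac1N\sum_{n=1}^N\big|f(T^{P(n)}x)\,g\circ S^{P(n)}\big|\Big\|_{L^2(Y)}\le2\,\cM f(x)\,\|g\|_2\ .
$$
For bounded $f$, this extends the convergence to all $g\in L^2(Y)$. For $f\in L^2(X)$, choose bounded $f_i$ with $\sum_i\|f-f_i\|_2<\infty$. We may then take for $X_f$ the set of those $x\in\bigcap_iX_{f_i}$ at which $\cM(f-f_i)(x)\to0$.
\end{proof}

\end{document}
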